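\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cl}[1]{\overline{\cF_{[#1]}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hilb}{Hilb}

\title[Betti strata and a Calabi-Yau fivefold]{Closures of the Betti strata of quaternary quartics and a Calabi-Yau fivefold of power sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
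Kapustka, Kapustka, Ranestad, Schenck, Stillman and Yuan divided the nondegenerate quartic forms in four variables into $19$ irreducible strata, using the Betti tables of their apolar Gorenstein rings. We determine the closure of every stratum exactly. This gives nine new containments, shows that there are no others, and locates every failure of the frontier property. We then answer their question about the powersum variety of the open stratum: for a general quaternary quartic $F$, the variety $VSP(F,10)$ is a smooth, simply connected Calabi-Yau fivefold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

\noindent
A quartic form $F\in R=\CC[y_0,\ldots,y_3]$ determines an Artinian Gorenstein ring $A_F=S/F^\perp$, where $S=\CC[x_0,\ldots,x_3]$ acts on $R$ by differentiation and $F^\perp$ is the annihilator of $F$. We consider two problems about this correspondence. The first is how the Betti table of $A_F$ changes when $F$ specializes. The second is to describe the variety of power sum presentations of a general $F$.

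Let $U\subset \PP(R_4)=\PP^{34}$ be the set of \emph{nondegenerate} quartics, those annihilated by no linear form. Schenck, Stillman and Yuan \cite{SSY} showed that $16$ Betti tables occur on $U$, each determined by its second row $[b_{12}b_{23}b_{34}]$. In \cite{KKRSSY}, the type $[300]$ is split into three parts and the type $[441]$ into two. The main theorem \cite[Theorem 1.3]{KKRSSY} says that the resulting $19$ \emph{Betti strata} $\cF_B$ are irreducible, and lists containments $\cF_C\subset\overline{\cF_B}$ among them. The same paper excludes some further containments. It also observes that $\overline{\cF_B}$ need not be a union of strata, so that no list of containments can describe the closures.

It turns out that six additional subsets are enough to describe them all. Let $Q_F$ be the ideal generated by the quadrics in $F^\perp$. Its possible shapes are recalled in Theorem \ref{known}.

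\begin{definition}\label{special}
Inside the strata we distinguish the following subsets.
\begin{enumerate}
\item $\cF'_{[310]}$ and $\cF'_{[441a]}$: the plane conic in $V(Q_F)$ is singular.
\item $\cF'_{[320]}$: the cubic curve $V(Q_F)$ is not a smooth twisted cubic.
\item $\cF'_{[331]}$: the scheme $V(Q_F)$ is a plane with an embedded point.
\item $\cF'_{[420]}$: the finite scheme $V(Q_F)$ has a planar subscheme of length $4$.
\item $\cF''_{[441a]}$: in suitable coordinates $Q_F=(x_1x_3,x_2x_3,x_3^2,q(x_1,x_2))$.
\end{enumerate}
\end{definition}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|l|}
\hline $B$ & types $C$ directly below $B$ & additional sets\\
\hline $[000]$ & $[100]$ & \\
$[100]$ & $[200]$ & \\
$[200]$ & $[210]$, $[300a]$ & \\
$[210]$ & $[310]$ & $\cF'_{[320]}$, $\cF'_{[420]}$\\
$[300a]$ & $[300b]$, $[400]$ & \\
$[300b]$ & $[300c]$, $[310]$, $[320]$ & \\
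$[300c]$ & $[331]$, $[420]$ & $\cF'_{[310]}$, $\cF'_{[320]}$\\
$[310]$ & $[331]$, $[430]$ & $\cF'_{[320]}$, $\cF'_{[420]}$\\
$[320]$ & $[420]$ & $\cF'_{[331]}$\\
$[331]$ & $[441a]$ & \\
$[400]$ & $[420]$ & \\
$[420]$ & $[430]$, $[441a]$ & \\
$[430]$ & $[441b]$, $[550]$ & $\cF'_{[441a]}$\\
$[441a]$ & $[551]$ & \\
$[441b]$ & $[562]$ & $\cF''_{[441a]}$\\
$[550]$ & $[551]$ & \\
$[551]$ & $[562]$ & \\
$[562]$ & $[683]$ & \\
$[683]$ & & \\
\hline
\end{tabular}
\vskip .1in
\caption{Closures of the Betti strata}\label{closuretable}
\end{table}

Let $\le$ be the partial order on the $19$ types generated by the first two columns of Table \ref{closuretable}. Closures of strata are always taken in $U$.

\begin{theorem}\label{closures}
For every type $B$, the closure $\overline{\cF_B}$ is the union of the strata $\cF_C$ with $C\le B$ and of the additional sets in row $B$ of Table \ref{closuretable}. Each additional set is a nonempty proper subset of its stratum. In particular, $\cF_C\subset\overline{\cF_B}$ if and only if $C\le B$, and exactly $13$ of the $19$ closures are unions of strata.
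\end{theorem}

Nine of these containments follow neither from \cite[Theorem 1.3]{KKRSSY} nor from the diagram \cite[Figure 1]{KKRSSY}. They are
\begin{gather*}
\cF_{[331]},\ \cF_{[420]},\ \cF_{[441a]}\ \subset\ \cl{300c},\\
\cF_{[430]},\ \cF_{[441b]},\ \cF_{[550]}\ \subset\ \cl{310}\ \subset\ \cl{210}.
\end{gather*}

We turn to power sums. The variety $VSP(F,s)\subset \Hilb_s(\PP^3)$ is the closure of the set of $s$-tuples of distinct points $[l_i]\in\PP^3=\PP(R_1)$ such that $F$ lies in the span of the $l_i^4$. The second main result of \cite{KKRSSY} identifies this variety for a general form in $18$ of the strata, with $s$ equal to the rank of the form. For the open stratum $\cF_{[000]}$ the rank is $10$ and only the dimension is given. The nature of this variety is the subject of \cite[Question 1.7]{KKRSSY}, which we answer as follows.

\begin{theorem}\label{CY}
Let $F$ be a general quaternary quartic and let $X=VSP(F,10)$.
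\begin{enumerate}
\item The points of $X$ are exactly the schemes of length $10$ apolar to $F$, and all of these are local complete intersections.
\item $X$ is a smooth irreducible projective fivefold. It is simply connected, $\omega_X\simeq\cO_X$, and $H^i(X,\cO_X)=0$ for $0<i<5$.
\item The schemes in $X$ through a general point of $\PP^3$ form a smooth K3 surface.
\end{enumerate}
\end{theorem}

Earlier powersum varieties with trivial canonical bundle include the K3 surface of a ternary sextic, due to Mukai \cite{Mukai}, the fourfold of a cubic in six variables, due to Iliev-Ranestad \cite{IR}, and the K3 surface of a quaternary quartic of rank $9$ in \cite[\S 5.1]{KKRSSY}. The surfaces in part (3) are of this last kind. Our proof that they are K3 surfaces is different and uses no computer calculation.

The main difficulty is that a limit of apolar schemes need not be apolar. Jelisiejew-Ranestad-Schreyer \cite{JRS} found such limits for quadrics and related them to lines on the inverse quadric. Kapustka-Kapustka-Ranestad \cite{KKR} met unsaturated limits for a special quaternary quartic, the square of a quadric. To exclude them for general $F$ we use the inverse of the catalecticant, a classical tool in this subject (see \cite{Dolgachev}), together with a commutation relation of the kind introduced by Strassen \cite{Strassen}. A non-apolar limit forces a line or a conic to be isotropic for the inverse catalecticant, and a general quartic admits no such curve.

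Our methods do not settle the following.

\begin{question}
What are the Picard number and the remaining Hodge numbers of $VSP(F,10)$? Is every small deformation of it again a powersum variety?
\end{question}

\subsection{Organization of the paper}
\begin{enumerate}
\item Section \ref{prelim} contains two lemmas on apolarity, and states the results on quadratic ideals and Hilbert schemes that we quote.
\item Section \ref{strata} proves Theorem \ref{closures}, starting from the classification in \cite{KKRSSY}.
\item Section \ref{vsp} proves Theorem \ref{CY}. It does not depend on that classification.
\end{enumerate}

\subsection{Notation}
We work over $\CC$. We identify $R_d$ with $S_d^*$, scaling the pairing so that $\langle g,l^d\rangle=g(l)$, and we often write $l$ for the point $[l]\in\PP^3$. For a homogeneous ideal $I\subset S$ we put $W(I)=(I_4)^\perp\subset R_4$, so that $F\in W(I)$ if and only if $I\subset F^\perp$. For a scheme $Z\subset\PP^3$ we put $W(Z)=W(I_Z)$, and we call $Z$ \emph{apolar} to $F$ if $F\in W(Z)$. In Sections \ref{prelim} and \ref{strata} the letters $h$, $L$ and $p$ stand for a nonzero linear form in $S$, a line and a point.

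\section{Preliminaries}\label{prelim}

\subsection{Apolarity and the catalecticant}
The \emph{catalecticant} of $F\in R_4$ is the symmetric map $C_F:S_2\to R_2$ given by $\langle g',C_F(g)\rangle=\langle gg',F\rangle$. Its kernel is $F^\perp_2$, and $C_{l^4}(g)=g(l)\,l^2$. When $C_F$ is invertible we define
\[
\beta_F(u,v)=\langle C_F^{-1}u,v\rangle\quad (u,v\in R_2),\qquad q_l=C_F^{-1}(l^2)\in S_2 .
\]
Then $\beta_F$ is symmetric, $q_l(m)=\beta_F(l^2,m^2)$, and $\langle q_lg,F\rangle=g(l)$ for all $g\in S_2$.

\begin{lemma}\label{families}
\begin{enumerate}
\item Let $(I_t)_{t\in T}$ be an algebraic family of ideals over an irreducible variety, with $\dim W(I_t)$ constant. Then $\bigcup_t W(I_t)$ is irreducible, and it is closed if $T$ is projective.
\item If $Z\subset \PP^3$ is reduced, then $F^\perp_2=(I_Z)_2$ for a general $F\in W(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the union is the image of a subbundle of $T\times R_4$. For (2), take points $l_i\in Z$ whose squares form a basis of $(I_Z)_2^\perp$. Equality holds for $F=\sum l_i^4$, and it is an open condition on $W(Z)$.
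\end{proof}

The first part of the next lemma is well known; compare \cite[Proposition 2.1]{JRS}. We will use twice that the socle of an Artinian Gorenstein local ring of embedding dimension at least $2$ lies in $\mm^2$. Indeed $\mm^2\ne0$, because the socle is one-dimensional, and every nonzero ideal contains the socle.

\begin{lemma}\label{frobenius}
Let $\Gamma$ be a finite scheme of length $\rk C_F$ that is apolar to $F$.
\begin{enumerate}
\item $(I_\Gamma)_2=F^\perp_2$, the scheme $\Gamma$ is Gorenstein, and $F$, as a linear form on $H^0(\cO_\Gamma(4))$, generates $\omega_\Gamma(-4)$.
\item Suppose that $C_F$ is invertible and $l\in\Gamma$. Then $q_l$ vanishes on $\Gamma\setminus\{l\}$, and $q_l(l)\ne0$ if and only if $l$ is a reduced point of $\Gamma$. If $\Gamma$ has embedding dimension $3$ at $l$, then $q_l$ is singular at $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subspace $(I_\Gamma)_2\subset F^\perp_2$ has codimension at most $\rk C_F$ in $S_2$. So the two spaces are equal and $S_2\to H^0(\cO_\Gamma(2))$ is onto. Trivialize $\cO_\Gamma(1)$ by a linear form and put $A=H^0(\cO_\Gamma)$. Then $F$ descends to a linear form $\phi$ on $A$. The pairing $\phi(ab)$ on $A=S_2/F_2^\perp$ is induced by $C_F$, so it is nondegenerate. This proves (1).

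In (2), the image $\bar q\in A$ of $q_l$ satisfies $\phi(\bar qa)=a(l)$ up to a nonzero constant. Hence $\bar q$ is nonzero and is killed by the maximal ideal of $l$. So it vanishes in the other local factors of $A$ and spans the socle of $\cO_{\Gamma,l}$. It is a unit there exactly when that ring is a field. If the embedding dimension is $3$, then $\bar q\in\mm^2$ and $\cO_{\Gamma,l}/\mm^2=\cO_{\PP^3,l}/\mm^2$, so $q_l$ is singular at $l$.
\end{proof}

\subsection{Quadratic ideals}
We use the following results from Theorem 1.3 and Sections 4--6 of \cite{KKRSSY}. In item (13) of that theorem, $[552]$ and $[021]$ are misprints for $[551]$ and $[210]$.

\begin{theorem}[\cite{KKRSSY}]\label{known}
The set $U$ is the disjoint union of the $19$ irreducible sets $\cF_B$. The type of $F$ is determined by $Q_F$, apart from the distinction between $[300a]$ and $[300b]$.
\begin{enumerate}
\item For every $F$ of the given type, $Q_F$ is as follows.
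\begin{itemize}
\item[{$[210]$}] $hI_L$.
\item[{$[331]$}] $hI_p$.
\item[{$[310]$}] $hI_L+(q)$ with $q\notin(h)$ and $q\notin I_L$.
\item[{$[441a]$}] $hI_p+(q)$ with $q\in I_p\setminus(h)$.
\item[{$[441b]$}] The ideal of two skew lines, or of a double line on a smooth quadric.
\item[{$[320]$}] The ideal of a cubic curve, generated by the maximal minors of a $2\times3$ matrix of linear forms.
\item[{$[430]$}] The ideal of a line and a scheme of length $3$.
\item[{$[420]$}] The ideal of a scheme of length $6$.
\item[{$[551]$}] The ideal of a scheme of length $5$.
\item[{$[400]$}] A complete intersection of four quadrics, equal to $F^\perp$.
\end{itemize}
For the types $[300a]$ and $[300b]$, $Q_F$ is a complete intersection of three quadrics. The type is $[300b]$ exactly when $F$ has an apolar scheme of length $7$.
\item For general $F$ of type $[430]$ or $[300c]$, $Q_F$ is the ideal of a line and three, respectively four, general points. For $[441a]$ and $[310]$ it is the ideal of a smooth conic and one, respectively two, general points. For $[420]$, $[320]$, $[441b]$ and $[331]$ it is the ideal of six general points, a smooth twisted cubic, two skew lines, and a plane with a point outside it, respectively.
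\item $\cF_C\subset\overline{\cF_B}$ for all pairs in the first two columns of Table \ref{closuretable} other than the four pairs in Proposition \ref{four} below.
\end{enumerate}
\end{theorem}

\subsection{Limits of twisted cubics and of pairs of lines}

\begin{theorem}\label{hilb}
\begin{enumerate}
\item \textup{(Piene-Schlessinger \cite{PS})} The flat limits of twisted cubics in $\PP^3$ are the curves defined by the maximal minors of a $2\times3$ matrix of linear forms, and the curves with ideal $(x_1x_3,x_2x_3,x_3^2,c)$ in suitable coordinates. Here $c\in\CC[x_0,x_1,x_2]$ is any nonzero cubic singular at $(1:0:0)$.
\item \textup{(Chen-Coskun-Nollet \cite[Theorem 1.1]{CCN})} The flat limits of pairs of skew lines are the pairs of skew lines, the double lines on smooth quadrics, and the curves with ideal $(x_1x_3,x_2x_3,x_3^2,q)$ in suitable coordinates. Here $q\in\CC[x_1,x_2]$ is any nonzero quadric.
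\end{enumerate}
\end{theorem}

From these ideals one reads off the Hilbert functions $3d+1$ in (1) and $2d+2$ in (2), for all $d\ge1$. By Lemma \ref{families}, a nondegenerate quartic therefore lies in $\cl{320}$ if and only if it is apolar to a curve in (1). It lies in $\cl{441b}$ if and only if it is apolar to a curve in (2).

\section{The closures of the Betti strata}\label{strata}

\subsection{Containments}
We begin by describing three of the closures through sums of powers.

\begin{lemma}\label{joins}
Let $F=G+l_1^4+\cdots+l_k^4$ be nondegenerate. If $G$ is apolar to a line and $k=3$, then $F\in\cl{430}$. If $G$ is apolar to a line and $k=4$, then $F\in\cl{300c}$. If $G$ is apolar to a plane conic, possibly singular, and $k=2$, then $F\in\cl{310}$.
\end{lemma}

\begin{proof}
In each case these forms make up an irreducible set, by Lemma \ref{families}(1). Its general member has the stated type, by Lemma \ref{families}(2) and Theorem \ref{known}(2).
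\end{proof}

The first containment below already appears in \cite[Figure 1]{KKRSSY}.

\begin{proposition}\label{four}
We have $\cF_{[420]}\subset\cl{320}$, $\cF_{[420]}\subset\cl{300c}$, $\cF_{[430]}\subset\cl{310}$ and $\cF_{[331]}\subset\cl{300c}$.
\end{proposition}

\begin{proof}
By irreducibility it suffices to treat a general form of the smaller stratum. Six general points lie on a twisted cubic, which gives the first containment. Two of the six points lie on a line, and a line and a point lie on a singular conic. So the second and third containments follow from Lemma \ref{joins}.

A general form of type $[331]$ is $y_3^4+G(y_0,y_1,y_2)$ in suitable coordinates. By Lemma \ref{joins} it is enough to show that every ternary quartic $G$ is a limit of sums of a binary quartic and three fourth powers. The closure $\mathcal A$ of the sums of three cubes is an irreducible hypersurface in the space of ternary cubics, defined by the Aronhold invariant. Consider the pairs $(x,G)$, with $x$ a nonzero linear form in $x_0,x_1,x_2$, such that the derivative $x(G)$ lies in $\mathcal A$. For fixed $G$ this is one homogeneous equation in $x$, so every $G$ occurs. For fixed $x$ the map $G\mapsto x(G)$ is a linear surjection, so the set of pairs is irreducible. For a general pair, $x(G)=l_1^3+l_2^3+l_3^3$ with all $x(l_i)\ne0$. Then $G-\sum l_i^4/(4x(l_i))$ is annihilated by $x$, so it is a binary quartic.
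\end{proof}

\begin{proposition}\label{additional}
Each additional set in row $B$ of Table \ref{closuretable} lies in $\overline{\cF_B}$.
\end{proposition}

\begin{proof}
We will use the following remark. Let $C$ be a line or a smooth conic, of degree $e$, and fix $o\in C$. Then a general element of $W(C)$ is a multiple of $o^4$ plus a sum of $2e$ fourth powers. Indeed, projection from $o^4$ maps the fourth powers of the points of $C$ to a rational normal curve of degree $4e-1$, and a general binary form of that degree has rank $2e$.

\smallskip\noindent\textbf{The set $\cF'_{[420]}$.} Let $Z=V(Q_F)$ meet the plane $V(h)$ in length at least $4$. The residual scheme has length at most $2$, so it lies on a line $L$, and $hI_L\subset Q_F$. As $Z$ is finite, a general quadric $q\in Q_F$ lies neither in $(h)$ nor in $I_L$, so it is a nonzerodivisor modulo $hI_L$. The ideals $hI_L+(q)$ with this property form an irreducible family with constant Hilbert function. The general one is the ideal of a conic and two points. Hence $F\in\cl{310}\subset\cl{210}$ by Lemmas \ref{families} and \ref{joins}.

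\smallskip\noindent\textbf{The set $\cF'_{[310]}$.} The subfamily of the previous family where the conic $V(h,q)$ is singular is again irreducible. Its general member is the ideal of two lines meeting at a point $o$, and two further points. Apply the remark to one of the lines. Since $o$ lies on the other line, a general apolar form is a form apolar to that other line plus four fourth powers. So $\cF'_{[310]}\subset\cl{300c}$.

\smallskip\noindent\textbf{The set $\cF'_{[441a]}$.} Consider the triples $(h,q,p)$ with $V(h,q)$ a singular conic and $q(p)=0$. They form a family of quadric surfaces over an irreducible base, with irreducible general fiber, so they form an irreducible set. The Hilbert function of $hI_p+(q)$ is constant, because $(hI_p:q)=(h)$. The general member is the ideal of two meeting lines and a point. As before, the remark gives $\cF'_{[441a]}\subset\cl{430}$.

\smallskip\noindent\textbf{The set $\cF'_{[320]}$.} A $1$-generic $2\times3$ matrix of linear forms on $\PP^3$ defines a smooth twisted cubic \cite[Chapter 6]{Eisenbud}. So the matrix defining $Q_F$ has a zero entry after row and column operations. Therefore $Q_F=hI_L+(q)$ with $q\in I_L\setminus(h)$. Such ideals form an irreducible family, with constant Hilbert function since $(hI_L:q)=(h)$. The general one is the ideal of a smooth conic and a line that meet at one point $o$. The remark applied to the line gives $\cF'_{[320]}\subset\cl{310}\subset\cl{210}$. Applied to the conic, it gives $\cF'_{[320]}\subset\cl{300c}$.

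\smallskip\noindent\textbf{The set $\cF'_{[331]}$.} We may assume that $Q_F=(x_1x_3,x_2x_3,x_3^2)$. The cubics $c\in\CC[x_0,x_1,x_2]$ singular at $(1:0:0)$ form a space of dimension $7$, so the map $c\mapsto c(F)\in R_1$ has a nonzero kernel. Thus $F$ is apolar to a curve in Theorem \ref{hilb}(1).

\smallskip\noindent\textbf{The set $\cF''_{[441a]}$.} Here $V(Q_F)$ is itself a curve in Theorem \ref{hilb}(2).
\end{proof}

\subsection{Obstructions}
Part (1) of the next lemma is a form of the semicontinuity used in \cite[\S6.1]{KKRSSY}.

\begin{lemma}\label{closed}
\begin{enumerate}
\item The numbers $b_{12},b_{23},b_{34}$ are upper semicontinuous on $U$.
\item If $F\in\cl{210}$, then $F^\perp$ contains an ideal $hI_L$. If $F\in\cl{331}$, then $F^\perp$ contains an ideal $hI_p$.
\item If $F\in\cl{300c}$, then some line lies on three independent quadrics of $F^\perp$. If $F\in\cl{430}$, then some line lies on four.
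\end{enumerate}
\end{lemma}

\begin{proof}
Since $F^\perp_1=0$, the number $b_{i,i+1}$ is the dimension of the kernel of the Koszul map $\bigwedge^{i-1}S_1\otimes F^\perp_2\to\bigwedge^{i-2}S_1\otimes S_3$. This is the kernel of $\mathrm{id}\otimes C_F$ on a fixed subspace of $\bigwedge^{i-1}S_1\otimes S_2$, which proves (1). The conditions in (2) and (3) hold for a general form of the stratum. They are closed because $[h]$, $L$ and $p$ move in projective varieties.
\end{proof}

The next proof adapts the limit argument given for type $[400]$ in \cite[\S 6.1]{KKRSSY}.

\begin{lemma}\label{ci}
The closure $\cl{300b}$ meets neither $\cF_{[300a]}$ nor $\cF_{[400]}$.
\end{lemma}

\begin{proof}
Suppose that $F$ has one of these two types and is a limit of forms $F_t$ of type $[300b]$, with apolar schemes $\Gamma_t$ of length $7$. By Lemma \ref{frobenius}, $(F_t^\perp)_2=(I_{\Gamma_t})_2$. The limit of these nets lies in $F^\perp_2$, so it generates a complete intersection ideal $N$. The limit $\Gamma$ of the $\Gamma_t$ lies in $V(N)$. The scheme $V(N)$ has length $8$ and imposes independent conditions in degrees at least $3$. So $\Gamma$ does too, and $F\in\lim W(\Gamma_t)=W(\Gamma)$. This is impossible for type $[300a]$.

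For type $[400]$, write $F^\perp=N+(q)$ and choose a cubic $g\in I_\Gamma\setminus N$. Then $gI_p\subset N$, where $p$ is the point at which $\Gamma$ and $V(N)$ differ. Also $g\equiv hq$ modulo $N$ for some $h\ne0$. Since $q$ is a nonzerodivisor modulo $N$, we get $hI_p\subset N$. The three quadrics generating $N$ then have a common factor, a contradiction.
\end{proof}

\begin{lemma}\label{skew}
The closure $\cl{441b}$ does not meet $\cF_{[551]}$.
\end{lemma}

\begin{proof}
Otherwise there is a form $F$ of type $[551]$ with $Q_F=J+(q')$, where $J$ is the ideal of a curve in Theorem \ref{hilb}(2) and $q'$ is a quadric. The scheme $Z=V(Q_F)$ has length $5$ and lies in no plane. It is Gorenstein by Lemma \ref{frobenius}. If $V(J)$ had no embedded point, $Z$ would have length $4$. So $J=(x_1x_3,x_2x_3,x_3^2,q(x_1,x_2))$.

On $V(J)$ the form $x_3$ vanishes away from $p=(1:0:0:0)$. Hence $p\in Z$, and $x_3$ is a nonzero socle element of $\cO_{Z,p}$. Among the generators of $Q_F$ only $q'$ can have a linear term at $p$. So the embedding dimension is at least $2$, and $x_3\in\mm^2$. It follows that, up to a scalar, $q'\equiv x_0x_3+q''(x_1,x_2)$ modulo $J$. The forms $q$ and $q''$ are coprime because $Z$ is finite. Eliminating $x_3$ gives
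\[
\cO_{Z,p}=\CC[x_1,x_2]/(q,x_1q'',x_2q'')=\CC[x_1,x_2]/\big((q)+(x_1,x_2)^3\big).
\]
This ring has a two-dimensional socle, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{closures}}
By Theorem \ref{known}(3) and Propositions \ref{four} and \ref{additional}, the closure $\overline{\cF_B}$ contains the stated union. Conversely, suppose $F\in\cF_C\cap\overline{\cF_B}$ with $C\not\le B$. By Lemma \ref{closed}(1), each digit of $C$ is at least the corresponding digit of $B$. Inspection of Table \ref{closuretable} leaves only the following cases.

\smallskip\noindent\textbf{Types $B=[210]$, $[310]$.} Here $C$ is $[320]$ or $[420]$, and $Q_F\supset hI_L$ by Lemma \ref{closed}(2). A smooth twisted cubic lies on no reducible quadric, so $F\in\cF'_{[320]}$ in the first case. In the second case, the scheme residual to $V(h)$ in $Z=V(Q_F)$ lies in $L\cap Z$. This has length at most $2$, since $Z$ is finite and cut out by quadrics. So $Z\cap V(h)$ has length at least $4$ and $F\in\cF'_{[420]}$.

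\smallskip\noindent\textbf{Type $B=[300b]$.} Here $C$ is $[300a]$ or $[400]$. Both are excluded by Lemma \ref{ci}.

\smallskip\noindent\textbf{Type $B=[300c]$.} Here $C$ is $[300a]$, $[300b]$, $[400]$, $[310]$ or $[320]$. In the first three cases every net in $F^\perp_2$ is a complete intersection, contrary to Lemma \ref{closed}(3). In the last two cases that lemma puts a line in $V(Q_F)$, so $F\in\cF'_C$.

\smallskip\noindent\textbf{Type $B=[320]$.} Here $C=[331]$. The form $F$ is apolar to a curve in Theorem \ref{hilb}(1), whose net of quadrics must be $F^\perp_2$. This net has a common factor, so it is spanned by $x_1x_3,x_2x_3,x_3^2$ in suitable coordinates. Thus $F\in\cF'_{[331]}$.

\smallskip\noindent\textbf{Types $B=[331]$, $[441a]$.} Here $C=[441b]$, and $Q_F\supset hI_p$ by Lemma \ref{closed}(2). As $Q_F$ is unmixed of codimension $2$, this gives $h\in Q_F$, which is impossible.

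\smallskip\noindent\textbf{Type $B=[430]$.} Here $C=[441a]$. By Lemma \ref{closed}(3), $V(Q_F)$ contains a line, so $F\in\cF'_{[441a]}$.

\smallskip\noindent\textbf{Type $B=[441b]$.} Here $C$ is $[551]$, which Lemma \ref{skew} excludes, or $[441a]$. In the latter case $Q_F$ contains the ideal of a curve in Theorem \ref{hilb}(2). Both ideals are generated by four quadrics, so they are equal and $F\in\cF''_{[441a]}$.

\smallskip
The additional sets are proper subsets of their strata by Theorem \ref{known}(2). It remains to see that they are nonempty. Computing second derivatives shows that
\[
F_0=y_0^3y_3+y_0y_1^3+y_0y_2^3\in\cF''_{[441a]}\subset\cF'_{[441a]},\qquad F_0+y_1^2y_2^2\in\cF'_{[331]}.
\]
For $\cF'_{[320]}$, apply Lemma \ref{families}(2) to a smooth conic and a general line meeting it. For $\cF'_{[310]}$, apply it to two meeting lines and two general points. For $\cF'_{[420]}$, apply it to four general points of a plane and two general points of $\PP^3$. These six points lie on exactly four independent quadrics, with finite base locus, so the type is $[420]$ by Theorem \ref{known}(1). \qed

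\section{$VSP(F,10)$ for a general quartic form}\label{vsp}

In this section $F$ is a general quartic. So $C_F$ is invertible, and $F$ is a sum of ten fourth powers \cite{AH}.

\subsection{Limits of apolar schemes}

\begin{lemma}\label{isotropic}
For general $F$ the following hold.
\begin{enumerate}
\item There is no line or smooth conic $C$ with $\beta_F(l^2,m^2)=0$ for all $l,m\in C$.
\item There is no point $l$ at which $q_l$ is singular. Consequently $\Omega=\{l\mid q_l(l)=0\}$ is a smooth quartic surface.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix nonzero subspaces $V,V'\subset R_2$ of dimensions $a,b$. Consider the locus of $F$ with $C_F$ invertible and $\beta_F(V,V')=0$. The derivative of $\beta_F(u,v)$ in the direction $G\in R_4$ is
\[
-\langle C_F^{-1}(u)\cdot C_F^{-1}(v),\,G\rangle .
\]
So the Zariski tangent space to the locus at any of its points is the annihilator of the span of $C_F^{-1}(V)\cdot C_F^{-1}(V')\subset S_4$. Choose bases of the two factors with leading monomials $u_1<\dots<u_a$ and $v_1<\dots<v_b$. The chain $u_1v_1<\dots<u_av_1<\dots<u_av_b$ shows that the span has dimension at least $a+b-1$. Hence the locus has codimension at least $a+b-1$.

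For (1), take $V=V'$ to be the span of the squares of the points of $C$. A line gives codimension at least $5$, and lines depend on $4$ parameters. A smooth conic gives codimension at least $9$, and conics depend on $8$ parameters. For (2), take $V=\CC l^2$ and $V'=lR_1$. The codimension is at least $4$, and $l$ depends on $3$ parameters. Finally, the differential of the quartic $l\mapsto\beta_F(l^2,l^2)$ is $m\mapsto4\beta_F(l^2,lm)$, which we have just shown is nonzero for $l\neq0$.
\end{proof}

\begin{lemma}\label{dependent}
Let $\Gamma\subset\PP^3$ be a scheme of length $10$ with $\dim W(\Gamma)<10$. Then there is a line or a smooth conic $C$ such that $l^4\in W(\Gamma)$ for all $l\in C$.
\end{lemma}

\begin{proof}
Let $x$ be a general linear form and put $h_i=\dim(S/(I_\Gamma,x))_i$. Then $\sum h_i=10$ and $h_0+\dots+h_4=\dim W(\Gamma)<10$, so $h_i\ge1$ for $i\le5$. By Macaulay's bound, $h_i\le1$ implies $h_{i+1}\le1$ for $i\ge1$.

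If $h_4\ge2$, the sequence $(h_i)$ must therefore be $(1,2,2,2,2,1)$. Then $\Gamma$ lies on a plane conic $C'$, and $W(\Gamma)=W(C')$ because both have dimension $9$. Take for $C$ a component of the reduced curve underlying $C'$.

If $h_4=1$, choose a nonzero quintic annihilated by $(I_\Gamma,x)$. Its first derivatives lie in the one-dimensional space $W((I_\Gamma,x))$. So the quintic is a power $l^5$, and $W((I_\Gamma,x))=\CC l^4$. Thus the closed set $\{m\mid m^4\in W(\Gamma)\}$ meets a general plane in exactly one point, and so it contains a line.
\end{proof}

Let $\cH\subset\Hilb_{10}(\PP^3)$ be the open set of local complete intersections that lie on no quadric.

\begin{proposition}\label{nobad}
For general $F$, every scheme in $VSP(F,10)$ is apolar to $F$, and every apolar scheme of length $10$ lies in $\cH$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the limit of a one-parameter family of reduced apolar schemes $\Gamma_t$. By Lemma \ref{frobenius}, the squares of the points of $\Gamma_t$ form a basis of $R_2$. In this basis and its dual, $C_G$ is diagonal for every $G\in W(\Gamma_t)$, in particular for $G=F$. Hence
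\begin{equation}\label{commute}
C_G\,C_F^{-1}\,C_{G'}=C_{G'}\,C_F^{-1}\,C_G
\end{equation}
for all $G,G'\in W(\Gamma_t)$. Let $W_0$ be the limit of the ten-dimensional spaces $W(\Gamma_t)$. It contains $F$ and $W(\Gamma)$, and \eqref{commute} holds on $W_0$ by continuity. If $l^4,m^4\in W_0$, then \eqref{commute} reads
\[
\beta_F(l^2,m^2)\,\big(g(m)\,l^2-g(l)\,m^2\big)=0\qquad\text{for all }g\in S_2 .
\]
So $\beta_F(l^2,m^2)=0$ whenever $l$ and $m$ are distinct points with $l^4,m^4\in W_0$. If $\dim W(\Gamma)<10$, the curve given by Lemma \ref{dependent} contradicts Lemma \ref{isotropic}(1). Hence $W(\Gamma)=W_0$, and $\Gamma$ is apolar to $F$.

Now let $\Gamma$ be any apolar scheme of length $10$. By Lemma \ref{frobenius} it is Gorenstein and lies on no quadric. By Lemmas \ref{frobenius}(2) and \ref{isotropic}(2), its embedding dimension is at most $2$ everywhere. A Gorenstein ideal of codimension at most $2$ in a regular local ring is a complete intersection, so $\Gamma\in\cH$.
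\end{proof}

\subsection{Smoothness and the canonical bundle}
Finite local complete intersections are unobstructed and smoothable, so $\cH$ is smooth and irreducible of dimension $30$. Put $\cZ_0=\cH$. Let $\cZ_1\subset\cH\times\PP^3$ be the universal scheme, with projections $\rho$ to $\cH$ and $\pi$ to $\PP^3$. Let $\cZ_2\subset\cZ_1\times_\cH\cZ_1$ be the open set of triples $(\Gamma,l,m)$ with $l\ne m$.

Each $\cZ_k$ is flat and quasi-finite over $\cH$. So the locus where $\Gamma$ is reduced is dense, and $\cZ_k$ is irreducible of dimension $30$. It is also smooth. Indeed, let $f_1,f_2,f_3$ be local equations of $\Gamma$ at $l$. The tangent space to $\cZ_1$ consists of the pairs $(\varphi,v)\in H^0(N_\Gamma)\oplus T_l\PP^3$ with $\varphi(f_i)(l)+df_i(v)=0$. These three conditions are independent, since the $\varphi(f_i)$ are arbitrary. For $\cZ_2$ the same holds at two distinct points.

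Let $\cI_k\subset\cZ_k\times R_4$ be defined by the condition $F\in W(\Gamma)$. It is a vector bundle of rank $10$ over $\cZ_k$, so it is smooth and irreducible of dimension $40$, and it dominates $R_4$. Let $X_k$ be its fiber over a general $F$. By generic smoothness, $X_k$ is smooth of pure dimension $5$. (This is the argument used for $VSP(F,9)$ in \cite[\S5.1]{KKRSSY}.) The theorem on fiber dimensions gives the following principle.
\begin{itemize}
\item[$(*)$] A given closed subset of codimension at least $c$ in an open subset of $\cI_k$ meets $X_k$ in codimension at least $c$, for general $F$.
\end{itemize}
In particular, reduced schemes are dense in $X_0$. With Proposition \ref{nobad} this gives $X_0=VSP(F,10)=X$. So $X$ and $X_1$ are smooth and projective, and Theorem \ref{CY}(1) holds. We keep the names $\rho:X_1\to X$ and $\pi:X_1\to\PP^3$ for the restricted maps.

\begin{proposition}\label{canonical}
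We have $\omega_X\simeq\cO_X$ and $\omega_{X_1}\simeq\omega_{X_1/X}\simeq\pi^*\cO(4)$.
\end{proposition}

\begin{proof}
We first work over $\cH$. Let $N$ be the normal bundle of $\cZ_1$ in $\cH\times\PP^3$. Then $T_\cH=\rho_*N$, and $\det N=\omega_\rho\otimes\pi^*\cO(4)$ by adjunction. Put $D=\det\rho_*\cO_{\cZ_1}$ and $E=\rho_*\pi^*\cO(4)$. As $\rho$ is finite and flat, every vector bundle $\mathcal V$ on $\cZ_1$ satisfies
\[
\det\rho_*\mathcal V\simeq\Nm(\det\mathcal V)\otimes D^{\rk\mathcal V},
\]
where $\Nm$ is the norm homomorphism on line bundles. Since $\rho_*\omega_\rho=(\rho_*\cO_{\cZ_1})^*$, we find $\Nm(\omega_\rho)\simeq D^{-2}$. Therefore
\[
\det T_\cH\simeq D^{-2}\otimes\Nm(\pi^*\cO(4))\otimes D^3\simeq\det E .
\]
Let $K$ be the kernel of the surjection $S_4\otimes\cO_\cH\to E$. It has rank $25$, and $X$ is the zero scheme of the section of $K^*$ given by $F$. So the normal bundle of $X$ in $\cH$ is $K^*|_X$. Its determinant is $\det E|_X$, and adjunction gives $\omega_X\simeq\cO_X$.

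Over $X$, the form $F$ is a section of $E^*=\rho_*(\omega_\rho\otimes\pi^*\cO(-4))$. By Lemma \ref{frobenius}(1) it generates $\omega_\rho\otimes\pi^*\cO(-4)$ at every point of $X_1$. This gives the second assertion.
\end{proof}

\subsection{A fibration in K3 surfaces}
We use the classical fact that a general sum of eight fourth powers in four variables has exactly two presentations of length eight; see \cite[Theorem 1.1]{COV}.

\begin{proposition}\label{K3}
The general fiber of $\pi:X_1\to\PP^3$ is a smooth K3 surface, and $X$, $X_1$ and $X_2$ are irreducible.
\end{proposition}

\begin{proof}
Choose a dense open set $\cI_2^\circ\subset\cI_2$ of points $(\Gamma,l,m,F)$ with the following properties: $C_F$ is invertible, $\Gamma$ is reduced, the quadric $V(q_l)$ through $\Gamma\setminus\{l\}$ is smooth, and the sum $F''$ of the eight terms of $F$ belonging to $\Gamma\setminus\{l,m\}$ has exactly two presentations of length eight. The identity $\langle q_lg,F\rangle=g(l)$ shows that the coefficient of $l^4$ in $F$ is $1/q_l(l)$. So
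\[
F''=F-\frac{l^4}{q_l(l)}-\frac{m^4}{q_m(m)}
\]
depends only on $(F,l,m)$. Hence at most two points of $\cI_2^\circ$ lie over any triple $(F,l,m)$. As $q_l(m)=0$, the fibers of $\cI^\circ_2$ over pairs $(F,l)$ have dimension at most $2$. It follows that $\cI_2$, and with it $\cI_1$, dominates the $38$-dimensional variety $R_4\times\PP^3$. By generic smoothness and $(*)$, every component of $X_1$ and of $X_2$ dominates $\PP^3$ through the point $l$.

Fix a general pair $(F,l)$, and let $Y$ and $T$ be the fibers of $\cI_1$ and $\cI_2$ over it. Both are smooth of pure dimension $2$, and $T\cap\cI_2^\circ$ is dense in $T$. The surface $Y=\pi^{-1}(l)$ is projective, and $\omega_Y$ is trivial by Proposition \ref{canonical}. Since $l\notin\Omega$, the point $l$ is a reduced point of every $\Gamma\in Y$. So the universal scheme over $Y$ is the disjoint union of a section and of $T$. Thus $T\to Y$ is finite and flat of degree $9$, and
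\[
\omega_T\simeq f^*\cO_Q(4),\qquad\text{where } f:T\to Q=V(q_l),\quad(\Gamma,l,m)\mapsto m .
\]
Here $Q$ is a smooth quadric, and $f$ is at most two-to-one on a dense open subset of $T$. So each component of $T$ maps onto $Q$, and the degrees add up to at most $2$. Each component carries a nonzero $2$-form, so none is birational to $Q$. Therefore $T$ is connected and $f$ has degree $2$.

The Grauert-Riemenschneider theorem gives $R^1f_*\omega_T=0$, hence $R^1f_*\cO_T=0$. The sheaf $f_*\cO_T$ is reflexive on a smooth surface, so $f_*\cO_T=\cO_Q\oplus M^{-1}$ for a line bundle $M$. Computing $f_*\omega_T$ by duality and by the projection formula, we get
\[
\cO_Q(-2)\oplus M(-2)\simeq\cO_Q(4)\oplus M^{-1}(4).
\]
Taking determinants gives $M=\cO_Q(6)$. So
\[
H^1(T,\cO_T)=H^1(Q,\cO_Q)\oplus H^1(Q,\cO_Q(-6))=0 .
\]
By the trace map, $\cO_Y$ is a direct summand of the direct image of $\cO_T$. So $Y$ is connected with $H^1(Y,\cO_Y)=0$, and it is a K3 surface.

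All components of $X_1$ and $X_2$ dominate $\PP^3$, and the general fibers $Y$ and $T$ are irreducible. So $X_1$, $X_2$ and $X=\rho(X_1)$ are irreducible.
\end{proof}

\begin{proposition}\label{vanishing}
$H^i(X,\cO_X)=0$ for $0<i<5$.
\end{proposition}

\begin{proof}
The map $\pi$ is a surjection of smooth projective varieties with connected fibers and relative dimension $2$. For such a map, Koll\'ar \cite[Theorem 2.1 and Proposition 7.6]{Kollar} shows that all the sheaves $R^j\pi_*\omega_{X_1}$ are torsion free, and that $R^2\pi_*\omega_{X_1}\simeq\omega_{\PP^3}$. Since the general fiber is a K3 surface, these sheaves vanish for $j\ne0,2$. Using $\omega_{X_1}\simeq\pi^*\cO(4)$, we see that the only nonzero direct images of $\cO_{X_1}$ are
\[
\pi_*\cO_{X_1}=\cO_{\PP^3},\qquad R^2\pi_*\cO_{X_1}=\cO_{\PP^3}(-8).
\]
The Leray spectral sequence gives $H^i(X_1,\cO_{X_1})=0$ for $0<i<5$. Finally, $\cO_X$ is a direct summand of $\rho_*\cO_{X_1}$.
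\end{proof}

\subsection{The fundamental group}
Let $\Delta\subset\cH$ be the irreducible set of schemes made of one component of length $2$ and eight reduced points. Its closure is the whole nonreduced locus. To see this, let $f_1,f_2,f_3$ be local equations of $\Gamma$ at a nonreduced point, and let $g_1,g_2,g_3$ be local equations of a subscheme $\xi\subset\Gamma$ of length $2$ at that point. For small $t\ne0$, the deformation of $\Gamma$ given by $f_i+tg_i$ has $\xi$ as a connected component. The other components can then be smoothed. By $(*)$, the general point of any prime divisor of $X$ is therefore reduced or in $\Delta$.

\begin{lemma}\label{multiple}
If a prime divisor $P\subset X_1$ maps onto a divisor of $\PP^3$, then $\pi$ is smooth at the general point of $P$.
\end{lemma}

\begin{proof}
Suppose first that $\pi(P)=\Omega$. By Lemma \ref{frobenius}(2), the ramification divisor of $\rho$ has support $\pi^{-1}(\Omega)$. It is reduced, because at the general point of each component we have $\Gamma\in\Delta$ and so the ramification index is $2$. By Proposition \ref{canonical} it is linearly equivalent to $\pi^*\Omega$. The difference between $\pi^*\Omega$ and the ramification divisor is thus effective and linearly trivial, hence zero. So $\pi^*\Omega$ is reduced, and the claim follows from generic smoothness of $P\to\Omega$.

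Otherwise the general point of $P$ lies in the open set $\cI_1^\circ\subset\cI_1$ where $C_F$ is invertible and $l$ is a reduced point of $\Gamma$. The map $\pi$ is a base change of $\Phi:\cI_1\to R_4\times\PP^3$. By $(*)$, it suffices to show that the critical locus of $\Phi$ contains no divisor of $\cI_1^\circ$.

The locus in $\cI_1^\circ$ where $\Gamma$ is nonreduced is irreducible, being the closure of the locus where $\Gamma\in\Delta$. It dominates $R_4\times\PP^3$: the cover $T\to Y$ in the proof of Proposition \ref{K3} is ramified, since $\omega_Y$ is trivial and $\omega_T$ is not. By generic smoothness, $\Phi$ is smooth at the general point of this locus.

Now let $\Gamma=\{l,l_1,\dots,l_9\}$ be reduced. All coefficients of $F$ are nonzero, as $C_F$ is invertible. So $\Phi$ is smooth at this point if $\CC l^4+\sum l_i^3R_1=R_4$, that is, if no nonzero quartic through $l$ is singular at all the $l_i$. The quartic $q_l^2$ is singular at the $l_i$ and does not vanish at $l$. Hence at a critical point there are two independent quartics singular at $l_1,\dots,l_9$. We show that the set of such $9$-tuples contains no divisor of $(\PP^3)^9$.

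If it did, then after reordering there would be a surface of such points $l_9$ for general $l_1,\dots,l_8$. The quartics singular at eight general points form a vector space of dimension $3$ \cite{AH}. So they are the products of two members of the pencil of quadrics through these points. Suppose $l_9$ is neither on the base curve of the pencil nor the vertex of one of its four cones. Then exactly one member passes through $l_9$, and it is smooth there. Its square is the only product singular at $l_9$. So the points $l_9$ in question form at most a curve, a contradiction.
\end{proof}

\begin{proposition}\label{pi1}
$X$ is simply connected.
\end{proposition}

\begin{proof}
We use a lemma of Nori \cite[Lemma 1.5]{Nori}. Consider a dominant morphism of smooth connected varieties with connected general fiber, such that each fiber outside a subset of codimension $2$ in the base contains a smooth point of the morphism. Then the fundamental groups of the general fiber, the source and the base form an exact sequence. By Lemma \ref{multiple} this applies to $\pi$. As K3 surfaces and $\PP^3$ are simply connected, so is $X_1$.

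Hence $\rho$ lifts to a map $\tilde\rho:X_1\to\tilde X$ to the universal cover of $X$. Its image is open and compact, so $\tilde\rho$ is onto. It is not injective, since otherwise $\rho$ would be unramified, whereas $\omega_{X_1/X}\simeq\pi^*\cO(4)$ is nontrivial. So the set of $(\Gamma,l,m)\in X_2$ with $\tilde\rho(\Gamma,l)=\tilde\rho(\Gamma,m)$ is nonempty. It is open and closed, and $X_2$ is connected, so it is all of $X_2$. Therefore $\tilde\rho$ is constant on the fibers of $\rho$, and $\tilde X\to X$ is bijective.
\end{proof}

Part (1) of Theorem \ref{CY}, together with the smoothness and the dimension of $X$, was established before Proposition \ref{canonical}. Propositions \ref{canonical}, \ref{K3}, \ref{vanishing} and \ref{pi1} give the rest of parts (2) and (3). This completes the proof of Theorem \ref{CY}. \qed

\end{document}
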